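# Closed minimal surfaces in Riemannian manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension at least four contains a closed branched minimal surface, and in fact at least two. There are infinitely many unless two of them intersect and have incommensurable areas. For a generic metric their union is dense. The proofs use a min-max theory for maps from surfaces whose topology changes with the parameter.

## 1. Introduction

A *minimal map* is a nonconstant weakly conformal harmonic map $u:S\to(M,g)$ from a closed connected Riemann surface. Such a map is a branched minimal immersion. A *closed minimal surface* is the image $\Sigma$ of a minimal map, and $|\Sigma|=\mathcal H^2(\Sigma)$ is its area. We count images, so multiple covers do not give new surfaces.

Does every closed Riemannian manifold of dimension $n\ge3$ contain a closed minimal surface, and how many are there?

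**Known results.** For $n=3$, Yau's conjecture that there are infinitely many was proved by Song [So], following Marques–Neves [MN]. Irie–Marques–Neves [IMN] proved density for generic metrics. These proofs rely on regularity theory in codimension one. In higher codimension, Almgren's theory [A2] gives a stationary integral varifold, which is not known to be a branched surface.

Classical minimal surfaces exist under topological hypotheses: a nonzero higher homotopy group [SU1], an incompressible surface [SY, SU2], or nonzero second homology [Ch]. Building on Colding–Minicozzi [CM], Zhou developed min-max theory for tori [Z1] and for higher genus [Z2]. Rivière [Ri] and Pigati–Rivière [PR] gave another approach. These theories need a nontrivial sweepout by maps from a fixed surface, and [PR] asks how to adapt the Gromov–Guth sweepouts to this setting.

The best general result I know is due to Cheng and Zhou [CZ]: every closed manifold of dimension $4$ or $5$ contains one closed minimal surface. Their theorem also covers oriented manifolds with $H_4\neq0$ or $H_5\ne0$.

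**New results.** Let $(M,g)$ be any closed connected smooth Riemannian manifold of dimension $n\ge4$.

**Theorem A.** *Either $M$ contains infinitely many closed minimal surfaces, or it contains two closed minimal surfaces $\Sigma,\Sigma'$ such that $\Sigma\cap\Sigma'\neq\emptyset$ and $|\Sigma|/|\Sigma'|$ is irrational.*

Together with the three-dimensional case, this settles the existence problem.

**Corollary.** *Every closed Riemannian manifold of dimension at least three contains at least two closed minimal surfaces.*

**Theorem B.** *Let $\chi\ge0$ be a nonzero smooth function supported in an open set $U\subset M$. There is $C=C(M,g,\chi)$ with the following property. For every $\tau\in(0,1]$ there is $t\in(0,\tau)$ such that every metric in a $C^\infty$ neighbourhood of $(1+t\chi)g$ has a closed minimal surface that meets $U$ and has area at most $C\tau^{-(n-2)/2}$.*

*Consequently, for a $C^\infty$-generic metric, and for a generic metric in any conformal class, there are infinitely many closed minimal surfaces and their union is dense in $M$.*

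For generic metrics in dimension $n\geq5$ these surfaces are embedded, by theorems of Moore [Mo] and White [Wh]. We do not use this fact. I do not know whether the second alternative of Theorem A can be removed, so infinitude for *every* metric is not proved here.

**Method.** Section 2 proves compactness for almost conformal Palais–Smale sequences. Section 3 constructs sweepouts of sublinear area whose slices have only isolated singularities. Points have zero capacity, so these singularities do not affect the min-max argument of Section 4. Section 5 proves Theorem B. Section 6 proves Theorem A, using a nonlocal functional on a product of $M$ with a torus, under which different components of a surface repel each other.

Throughout, $m=n-2$. Chains and cohomology have $\mathbb Z_2$ coefficients, and measures carry the weak topology. We use two standard facts.

**(F1)** Suppose the target has bounded curvature and injectivity radius bounded below. By the monotonicity formula, a minimal map has area at least $cr^2$ in every ball of radius $r\le r_0$ centred on its image. Thus its area is bounded below, and its diameter is bounded in terms of its area.

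**(F2)** The area measure of a minimal map with image $\Sigma$ is a positive integer multiple of $\mathcal H^2|_\Sigma$. This follows from unique continuation and the factorization theory of [GOR].

## 2. A compactness theorem

Let $(N,g_N)\subset\mathbb R^Q$ be a closed isometrically embedded manifold, with nearest point projection $\Pi$. For a $W^{1,2}$ map $u$ on a Riemann surface, define measures on the domain by
$$e(u)=\tfrac12\big(|\partial_1u|^2+|\partial_2u|^2\big)\,dz,\qquad a(u)=|\partial_1u\wedge\partial_2u|\,dz,$$
where $dz$ is Lebesgue measure in a conformal chart. Then $a(u)\le e(u)$, with equality exactly when $u$ is weakly conformal.

Let $\varphi>0$ be smooth on $N$. The energy for the metric $\varphi g_N$ is $E_\varphi(u)=\int\varphi(u)\,e(u)$. For $v\in W^{1,2}\cap L^\infty(S,\mathbb R^Q)$ put $\|v\|=\|v\|_\infty+\|dv\|_2$. Then
$$\delta E_\varphi(u)[v]:=\frac{d}{dt}\Big|_{t=0}E_\varphi(\Pi(u+tv))=\int\varphi(u)\langle du,dv\rangle+B(u)(du,du)\cdot v, \tag{1}$$
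where $B$ is a smooth vector-valued quadratic form determined by $N$ and $\varphi$.

Call a sequence $u_j\in W^{1,2}(S_j,N)$, on closed Riemann surfaces, *almost minimal for $\varphi$* if:

- $\int e(u_j)$ is bounded and $\int (e(u_j)-a(u_j))\to0$;
- $|\delta E_\varphi(u_j)[v]|\le\varepsilon_j\|v\|$ for all $v$, where $\varepsilon_j\to0$.

Let $\mathcal M_{g_N}(\varphi,\gamma)$ be the set of finite sums of measures $u_*a(u)$, where $u$ is a minimal map for $\varphi g_N$ of genus at most $\gamma$. Here $a(u)$ is computed with $g_N$, and the empty sum is allowed.

**Theorem 2.1.** *Let $u_j$ be almost minimal for $\varphi$. Suppose the $S_j$ have a bounded number of components, each of genus at most $\gamma$. Then a subsequence of $(u_j)_*e(u_j)$ converges to an element of $\mathcal M_{g_N}(\varphi,\gamma)$.*

We pass to subsequences freely. The first lemma uses a symmetrization familiar from vortex dynamics [De].

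**Lemma 2.2.** *Let $\mathcal K(z)=z/(2\pi|z|^2)$ on $\mathbb R^2$. If $\sigma$ is a finite $\mathbb R^Q$-valued measure and $(P_1,P_2)=\mathcal K*\sigma$, then $\int|P_1\wedge P_2|\le C\,|\sigma|(\mathbb R^2)^2$.*

*Proof.* By antisymmetry, for almost every $z$,
$$P_1\wedge P_2(z)=\tfrac12\iint\det\big(\mathcal K(z-a),\mathcal K(z-b)\big)\,d\sigma(a)\wedge d\sigma(b).$$
The determinant vanishes if $a=b$. Otherwise its absolute value is at most
$$\frac{|a-b|\min(|z-a|,|z-b|)}{|z-a|^2|z-b|^2}.$$
The integral of this function in $z$ is finite, and by scaling it does not depend on $a,b$. ∎

The next lemma follows the pattern of Lions' concentration-compactness lemma [Li].

**Lemma 2.3.** *There is $\varepsilon_*=\varepsilon_*(N,\varphi)>0$ with the following property. Let $u_j$ be almost minimal on a fixed Riemann surface, with $u_j\rightharpoonup u$ in $W^{1,2}$ and $e(u_j-u)\to\nu$. Then $\nu$ is a finite sum of atoms of mass at least $\varepsilon_*$. The map $u$ is smooth, weakly conformal, and harmonic for $\varphi g_N$.*

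*Proof.* Work in a coordinate disc. Note that $e(u_j)\to\vartheta:=e(u)+\nu$. Testing (1) with $v/\varphi(u_j)$ gives
$$\Big|\int\langle du_j,dv\rangle\Big|\le C\int|v|\,e(u_j)+C\varepsilon_j\|v\|,$$
where the first constant depends only on $N$ and $\varphi$. By Hahn–Banach,
$$\Delta u_j=\sigma_j+\operatorname{div}X_j,$$
where $\|X_j\|_2\to0$, and $|\sigma_j|$ is at most $Ce(u_j)$ plus a measure of mass $o(1)$. In particular $|\Delta u|\le C\vartheta$.

Put $w_j=u_j-u$, so that $w_j\to0$ in $L^2$. For $\eta\in C_c^\infty$ we have $\Delta(\eta w_j)=\tilde\sigma_j+\operatorname{div}\tilde X_j$, with
$$\tilde\sigma_j=\eta(\sigma_j-\Delta u)-\nabla\eta\cdot X_j-w_j\Delta\eta,\qquad \tilde X_j=\eta X_j+2w_j\nabla\eta .$$
The operator $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^2(\mathbb R^2)$, so
$$\eta\nabla w_j=\mathcal K*\tilde\sigma_j+o_{L^2}(1),\qquad \limsup|\tilde\sigma_j|(\mathbb R^2)\le C\int|\eta|\,d\vartheta. \tag{2}$$
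Lemma 2.2 gives $\limsup\int\eta^2a(w_j)\le C(\int|\eta|\,d\vartheta)^2$.

Since $\mathcal K\in L^1_{\rm loc}$, the functions $\mathcal K*\tilde\sigma_j$ are precompact in $L^1_{\rm loc}$. So (2) also gives $\nabla w_j\to0$ in $L^1_{\rm loc}$. Hence $|\nabla w_j|\rightharpoonup0$ in $L^2$, and $\int\eta^2|\nabla u||\nabla w_j|\to0$. It follows that
$$\int\eta^2a(u_j)\le\int\eta^2a(u)+\int\eta^2a(w_j)+o(1).$$
By almost conformality, the left side tends to $\int\eta^2d\vartheta$. Thus the nonnegative measure $\nu'=\nu+e(u)-a(u)$ satisfies $\int\eta^2d\nu'\le C(\int|\eta|\,d\vartheta)^2$. Therefore
$$\nu'(A)\le C\vartheta(A)^2\quad\text{for all Borel sets }A .$$
Partitioning the complement of the atoms of $\vartheta$ into sets of small $\vartheta$-measure shows that $\nu'$ is purely atomic. So $e(u)=a(u)$ and $\nu=\nu'$. At an atom, $\nu(\{z\})\le C\nu(\{z\})^2$, which gives $\varepsilon_*$.

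Away from the finitely many atoms, $u_j\to u$ strongly in $W^{1,2}_{\rm loc}$, so $u$ is weakly harmonic there. Points have zero capacity, so $u$ is weakly harmonic everywhere. It is smooth by Hélein's theorem [Hé]. ∎

**Lemma 2.4 (cutting).** *Let $u_j$ be almost minimal. Suppose $S_j$ contains a conformal cylinder $[0,3]\times S^1$ on which the energy tends to zero. Then one can cut along a circle $\{t_j\}\times S^1$, attach two discs, and extend $u_j$ over them with energy $o(1)$, so that the new sequence is almost minimal.*

*Proof.* Choose $t_j\in[1,2]$ with $\int_{\{t_j\}\times S^1}|\partial_\theta u_j|^2\to0$. On each disc take the harmonic extension in $\mathbb R^Q$, composed with $\Pi$.

Let $\eta$ be a cutoff with bounded gradient that vanishes on the discs and on $[1,2]\times S^1$, and equals $1$ outside the discs and the cylinder. For a test function $v$ on the new surface, $\eta v$ is a test function on $S_j$ with $\|\eta v\|\le C\|v\|$. The remainder $(1-\eta)v$ is supported where the energy is $o(1)$, so by (1) it contributes $o(1)\|v\|$. ∎

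*Proof of Theorem 2.1.* We may assume that $S_j$ is connected and of fixed genus.

*A fixed Riemann surface.* Apply Lemma 2.3. Around each atom, cut in the annulus $\{r_j\le|z|\le e^3r_j\}$, where $r_j\to0$ sufficiently slowly. This splits off an almost minimal sequence on $S^2$ whose energy tends to the mass of the atom. On the complement of the removed discs, $\|du_j-du\|_2\to0$, so that part contributes $u_*a(u)$. It remains to treat the sequences on $S^2$.

*Genus zero.* We induct on an integer $i\geq0$ with $\lim\int e(u_j)<2^i\varepsilon_*$. If $i=0$ there are no atoms. In general, by Hersch's lemma [He], we can compose with Möbius transformations so that $e(u_j)$ has centre of mass $0\in\mathbb R^3$. Each atom of the limit then carries at most half of the total mass. So the induction hypothesis applies to the sequences that split off.

*Positive genus.* We induct on the genus. By Mumford compactness and the collar lemma [Hu], or their elementary versions for tori, there are two cases.

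In the first case the conformal structures converge smoothly, after diffeomorphisms. Replacing them by their limit preserves almost minimality, by (1). The previous steps then apply.

In the second case $S_j$ contains an essential cylinder whose modulus tends to infinity. Some segment of length $3$ has energy $o(1)$. Cutting there leaves components of smaller genus. ∎

**Corollary 2.5.** *Let $g_j\to g$ smoothly on $M$, and let $\mu_j\in\mathcal M_{g_j}(1,\gamma)$ have bounded mass. Then a subsequence converges to some $\mu\in\mathcal M_g(1,\gamma)$. Along it, every limit of points of $\operatorname{supp}\mu_j$ lies in $\operatorname{supp}\mu$.*

*Proof.* By (F1) the number of summands is bounded. The energies for $g$ and $g_j$ differ by $\frac12\int(g-g_j)(du,du)$, whose first variation is $o(1)\|v\|$. The areas also differ by $o(1)$. So the maps are almost minimal for $g$, and Theorem 2.1 applies. The last assertion follows from (F1). ∎

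## 3. Sweepouts by nodal surfaces

A map on a simplicial complex is *piecewise smooth* if it is continuous and smooth on each closed simplex.

A *nodal family* $(Z,q,\Omega,G)$ consists of a finite simplicial complex $Z$ of pure dimension $D+2$, realized in a Euclidean space, a simplexwise affine map $q:Z\to\mathbb R^D$, a bounded open set $\Omega\subset\mathbb R^D$, and a piecewise smooth map $G:Z\to M$. We require:

- **(N1)** $q$ has rank $\min(\dim\sigma,D)$ on every simplex $\sigma$;
- **(N2)** every $(D+1)$-simplex meeting $q^{-1}(\overline\Omega)$ is a face of exactly two top simplices.

Let $x\in\overline\Omega$. The fibre $Z_x=q^{-1}(x)$ meets the $D$-skeleton in a finite set. Off this set it is a surface without boundary, made of polygons glued in pairs along edges. Separating the branches at the exceptional points, and discarding isolated points, gives a closed PL surface $S_x$. It may be disconnected, nonorientable or empty. Its orientation double cover has a bounded number of components, of genus at most some $\gamma=\gamma(Z)$.

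Within a top simplex the fibres are parallel, and they meet its boundary in $\mathcal H^2$-null sets. Hence, if $\Phi$ is continuous on each closed top simplex,
$$x\mapsto\int_{Z_x}\Phi\,d\mathcal H^2\quad\text{is continuous.} \tag{3}$$

For an affine $j$-simplex $\sigma\subset\Omega$ in general position, $q^{-1}(\sigma)$ is a polyhedral $(j+2)$-chain. By (N2), $\partial q^{-1}(\sigma)=q^{-1}(\partial\sigma)$. So we can define $\lambda\in H^m(\Omega)$ by its values on $m$-cycles $\mathsf c$:
$$\langle\lambda,\mathsf c\rangle=\deg_2\big(G:q^{-1}(\mathsf c)\to M\big).$$

**Proposition 3.1.** *There is $C_0=C_0(M,g)$ such that for every $p\ge1$ there is a nodal family with*
$$\lambda^p\neq0,\qquad \sup_{x\in\overline\Omega}\operatorname{Area}(G|_{Z_x})\le C_0\,p^{m/n}.$$

For families of cycles this is Guth's bend-and-cancel estimate [Gu], transferred to $M$ as in [LS]. The new point is to achieve (N1) and (N2). We keep all sheets graphical over a fixed plane, and then tilt the projection to the parameter space.

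*Proof.* Put $L=\lceil p^{1/n}\rceil$, $I=[0,L]^2$ and $T=(\mathbb R/L\mathbb Z)^m$.

**Step 1: the parameter space.** Let $X=T^p/\mathfrak S_p$ be the symmetric product. Triangulate it using a sufficiently subdivided invariant linear triangulation of $T^p$. Embed $X$ piecewise linearly in some $\mathbb R^D$. Let $P$ be a compact regular neighbourhood, with a PL retraction $r:P\to X$.

Triangulate $P$ so that on each top simplex $\sigma$ we have $r=\{y_1^\sigma,\dots,y_p^\sigma\}$ with affine maps $y_i^\sigma:\sigma\to T$. On common faces these unordered lists of maps agree. So $\Xi=\sum_{\sigma,i}\operatorname{graph}(y_i^\sigma)$ is a $D$-chain in $P\times T$ with boundary in $\partial P\times T$. Its slice $\Xi_c$ at a generic $c\in T$ is a relative cycle in $P$. The dual class $\alpha\in H^m(P)$ does not depend on $c$.

We check the classical fact that $\alpha^p|_X\ne0$. Since $m\ge2$, the diagonals have codimension at least two, so $X$ has a mod $2$ fundamental class. Take distinct generic points $c_1,\dots,c_p$, and put $x_0=\{c_1,\dots,c_p\}\in X$. Represent the $i$th factor of $\alpha^p$ by the dual class supported on $\Xi_{c_i}$. The product is then supported on $r^{-1}(x_0)$.

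Near this set, label the points so that $y_i$ is near $c_i$. The $i$th factor is there the pullback by $y_i$ of the generator of $H^m(T,T\setminus c_i)$. Since $(y_1,\dots,y_p)$ is a chart of $X$ at $x_0$, we get $\langle\alpha^p,[X]\rangle=1$.

**Step 2: bending.** Triangulate $I$ by cutting its unit squares along parallel diagonals. Let $v_1,\dots,v_V$ be the vertices, and let $\beta_1,\dots,\beta_V$ be their piecewise linear hat functions. For $s\in[0,1]$ put
$$\theta_j(s)=\min\big(1,\max(0,Vs-j+1)\big),\qquad \Gamma(w,s)=\sum_{j=1}^V\min\big(\beta_j(w),\theta_j(s)\big).$$
As $s$ increases, the graph of $\Gamma(\cdot,s)$ rises from height $0$ to height $1$, one vertex at a time. Extend by $\Gamma(w,s+1)=\Gamma(w,s)+1$. Applying this in each coordinate gives a PL map $\Gamma:I\times T\to T$, which is $C(n)$-Lipschitz in $w$.

Call $y\in T$ *active* on a triangle $\tau\subset I$ if, for some vertex $v_j$ of $\tau$, some coordinate of $y$ lies in $[\frac{j-1}V,\frac jV]+\mathbb Z$. If $y$ is not active on $\tau$, each coordinate of $\Gamma(\cdot,y)|_\tau$ is an integer plus a sum of some of the three hat functions of $\tau$. So this restriction is one of at most $(8L)^m$ *standard* affine maps, and it is unchanged by small changes of $y$.

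**Step 3: cancelling.** Subdivide the cells $\sigma\times\tau$ to a triangulation of $P\times I$ on which all the maps $(x,w)\mapsto\Gamma(w,y_i^\sigma(x))$ are affine. Over each top simplex we have $p$ affine graphs. Delete equal graphs in pairs, and call the remaining ones *sheets*. Their sum is a $(D+2)$-chain $Z^0$ in $P\times I\times T$, with boundary in $\partial(P\times I)\times T$.

Each standard graph survives at most once. So over an interior point $(x,w)$ of a top simplex, with $w\in\tau$, the number of sheets is at most
$$(8L)^m+\#\{i: y_i(x)\text{ is active on }\tau\}. \tag{4}$$

Fix a smooth triangulation of $M$ and a simplexwise affine map $\varrho_0:M\to(0,1)^n$ that is injective on each simplex. These do not depend on $p$. Let $\varrho:M\to I\times T$ be a small generic translate of $L\varrho_0$.

For each $n$-simplex $\Delta$ of $M$, pull $Z^0$ back to $P\times\Delta$ by $\mathrm{id}\times\varrho|_\Delta$. Let $Z^1$ be the sum of these chains. By transversality, the boundary terms over the $(n-1)$-faces of $M$ cancel in pairs. Thus $\partial Z^1$ lies in $\partial P\times M$.

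**Step 4: gluing and tilting.** Triangulate $Z^1$ so that each top simplex comes from one sheet and one $\Delta$. Each $(D+1)$-simplex not contained in $\partial P\times M$ is a face of an even number of top simplices. Pair these arbitrarily, and glue disjoint copies of the top simplices according to the pairings. Barycentric subdivision gives a simplicial complex $Z$, with a map $(\xi,G):Z\to P\times M$.

Let $w:Z\to I$ be the first component of $\varrho\circ G$. Sheets are graphs, so $(\xi,w):Z\to\mathbb R^{D+2}$ is injective and affine on every simplex. Choose an open set $\Omega\supset X$ with $\overline\Omega\subset\operatorname{int}P$, and put
$$q=\xi-Aw,$$
where $A:\mathbb R^2\to\mathbb R^D$ is a small generic linear map.

The plane $\{(Aw,w)\}$ is in general position with respect to the finitely many simplices involved. This gives (N1). For small $A$ we have $\overline\Omega+AI\subset\operatorname{int}P$, which gives (N2).

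**Step 5: area.** Fix $x\in\overline\Omega$. The fibre $Z_x$ comes from the restrictions of the sheets to $\{(x+Aw,w):w\in I\}$. For small $A$ these restrictions are graphs over $w$ with slope at most $C(n)$.

For small $A$ we can also match the points of $r(x+Aw)$ with those of $r(x)$ at distance less than $1/V$, uniformly in $x$ and $w$. The points within this distance of a given point of $T$ are active on at most $18m$ triangles altogether: each coordinate involves at most three vertices, and each vertex lies in at most six triangles.

By (4), the total area of the graphs is therefore at most $C(n)(L^{m+2}+p)$. On each $\Delta$, the inverse of $\varrho$ is $C/L$-Lipschitz. Hence
$$\operatorname{Area}(G|_{Z_x})\le CL^{-2}(L^n+p)\le C_0p^{m/n}.$$

**Step 6: the class $\lambda$.** Let $z\in M$ be generic, with $\varrho(z)=(w_0,c')$. The map $\Gamma(w_0,\cdot)$ is a product of nondecreasing PL circle maps of degree one. So $c'$ has exactly one preimage $c$, which is also generic. The slice of $Z^1$ at $z$ is thus $\Xi_c$, and $q$ maps it to $\Xi_c-Aw_0$.

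It follows that $\langle\lambda,\mathsf c\rangle$ is the intersection number of $\mathsf c+Aw_0$ with $\Xi_c$. This equals $\langle\alpha,\mathsf c\rangle$. So $\lambda=\alpha|_\Omega$, and $\lambda^p\neq0$ by Step 1. ∎

## 4. Min-max theory for nodal families

Fix $p$ and a family given by Proposition 3.1, with genus bound $\gamma$. Let $N$ be $M$ or the product of $M$ with a torus, with any metric $g_N$. In the product case, regard $G$ as a map into $M\times\{0\}$.

Let $\mathcal P$ be the set of piecewise smooth maps $u:Z\to N$ homotopic to $G$. Let $\mu_x(u)$ be the area measure of $u|_{Z_x}$, pushed forward to $N$. By (3), it is continuous in $x$.

Let $\kappa:N\times N\to[0,1]$ be smooth and symmetric. Let $\rho:[0,\infty)\to[1,\infty)$ be smooth with $\rho'\ge0$. For a finite measure $\mu$ on $N$ put
$$\kappa\mu(z)=\int\kappa(z,z')\,d\mu(z'),\qquad F(\mu)=\int\rho(\kappa\mu)\,d\mu .$$
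When $\rho\equiv1$ this is the total area. The derivative of $F$ at $\mu$ is integration against
$$\varphi_\mu(z)=\rho(\kappa\mu(z))+\int\kappa(z,z')\,\rho'(\kappa\mu(z'))\,d\mu(z')\ \ge1 .$$
In particular,
$$F(\mu+\nu)\ge F(\mu)+\nu(N)\quad\text{for }\nu\ge0. \tag{5}$$
Both $F(\mu)$ and $\varphi_\mu\in C^\infty(N)$ depend continuously on $\mu$.

Call $\mu$ *critical* if $2\mu\in\mathcal M_{g_N}(\varphi_\mu,\gamma)$. The factor $2$ accounts for orientation covers.

For $0\le k\le p$, a *$k$-competitor* is a pair $(u,\Omega')$, where $u\in\mathcal P$ and $\Omega'\subset\Omega$ is open with $\lambda^k|_{\Omega'}\ne0$. Its *level* is $\sup_{x\in\Omega'}F(\mu_x(u))$. Let $W_k\geq 0$ be the infimum of the levels.

**Theorem 4.1.** *Let $(u^j,\Omega_j)$ be $k$-competitors whose levels tend to $W_k$. Along a subsequence, there are $x_j\in\overline{\Omega_j}$ such that $\mu_{x_j}(u^j)$ converges to a critical measure $\mu$ with $F(\mu)=W_k$.*

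*Proof.* Write $W=W_k$. By (5), the areas over $\overline{\Omega_j}$ are bounded.

**Step 1: passing to energy.** As in [CM, Z1], give the fibres the metric $h_j=(u^j)^*g_N+\delta_j^2g_Z$, where $g_Z$ is the Euclidean metric of $Z$. For $u\in\mathcal P$ let
$$\epsilon_x(u)=u_*\big(\tfrac12|du|_{h_j}^2\operatorname{vol}_{h_j}\big)\ \ge\ \mu_x(u),$$
computed on $Z_x$. We have $\frac12|du^j|_{h_j}^2\le1$, and $\operatorname{vol}_{h_j}(Z_x)$ tends to the area of $u^j|_{Z_x}$ uniformly as $\delta_j\to0$. So we can choose $\delta_j>0$ such that $\epsilon_x(u^j)-\mu_x(u^j)$ has mass at most $1/j$ for all $x$.

For piecewise smooth $v:Z\to\mathbb R^Q$ put
$$\|v\|_x=\sup_Z|v|+\|dv\|_{L^2(Z_x,h_j)},\qquad f_{x,v}(t)=F\big(\epsilon_x(\Pi(u^j+tv))\big).$$
Let $x\in\overline{\Omega_j}$ and $\|v\|_x\le2$. The energy density of $\Pi(u^j+tv)$ and its first two $t$-derivatives are bounded pointwise by $C(|du^j|^2+|dv|^2)$. The first two $t$-derivatives of the map itself are bounded. Hence
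$$|f_{x,v}'(t)|+|f_{x,v}''(t)|\le C \tag{6}$$
for $|t|\le1/C$, with $C$ independent of $j,x,v$. Moreover,
$$f'_{x,v}(0)=\delta E_\varphi(u^j|_{Z_x})[v],\qquad\varphi=\varphi_{\epsilon_x(u^j)}. \tag{7}$$

**Step 2: almost critical slices.** Put $s_j(x)=\sup\{|f'_{x,v}(0)|:\|v\|_x\le1\}$. We claim that, along a subsequence, there are $x_j\in\overline{\Omega_j}$ with $F(\mu_{x_j}(u^j))\to W$ and $s_j(x_j)\to0$.

Suppose not. Then there is $\eta>0$ such that, for large $j$, we have $s_j\ge2\eta$ on the compact set
$$C_j=\{x\in\overline{\Omega_j}:F(\mu_x(u^j))\ge W-\eta\}.$$
For each $x\in C_j$ choose $v$ with $\|v\|_x<1$ and $f'_{x,v}(0)<-\eta$. By (3), both inequalities persist near $x$. Take a finite subcover with fields $v_i$, and subordinate smooth functions $\psi_i\geq0$ with $\sum\psi_i\le1$ and equality on $C_j$. Put $v=\sum(\psi_i\circ q)v_i$.

The coefficients are constant on fibres. So $\|v\|_x\le2$ for all $x\in\overline\Omega$, and $f'_{x,v}(0)\le-\eta$ on $C_j$. By (5) and (6), the competitor $(\Pi(u^j+tv),\Omega_j)$ has level at most
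$$\max\big(W-\eta t+Ct^2,\ W-\eta+Ct\big)+o(1).$$
For a small fixed $t>0$ and large $j$, this is less than $W$. This contradiction proves the claim.

**Step 3: the limit.** We may assume $\mu_{x_j}(u^j)\to\mu$, so that $F(\mu)=W$. Let $\hat S_j$ be the orientation cover of $S_{x_j}$, and let $\hat u_j$ be the lifted map.

By the measurable Riemann mapping theorem [AB], $h_j$ makes $\hat S_j$ a Riemann surface. Its charts are quasiconformal with respect to the PL structure, so they preserve $W^{1,2}$ and the integrals in (1). By Step 1, the maps $\hat u_j$ have bounded energy, $\int(e(\hat u_j)-a(\hat u_j))\to0$, and $(\hat u_j)_*e(\hat u_j)\to2\mu$.

It remains to allow arbitrary test functions $v\in W^{1,2}\cap L^\infty(\hat S_j)$. Averaging over the deck transformation preserves the first variation and does not increase $\|v\|$. So we may assume that $v$ is defined on $S_{x_j}$.

For fixed $j$, approximate $v$ in $W^{1,2}$ by Lipschitz functions bounded by $\|v\|_\infty$. Using logarithmic cutoffs, we can make them vanish near the finitely many exceptional points. They then descend to Lipschitz functions on the polyhedron $Z_{x_j}$.

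Extend such a function to a Lipschitz function on the Euclidean space containing $Z$, with the same supremum bound, and mollify. The mollifications converge weakly in $W^{1,2}(S_{x_j})$, so suitable convex combinations converge strongly. Thus $v$ is a $W^{1,2}$ limit of restrictions of piecewise smooth functions on $Z$ that are bounded by $\|v\|_\infty$. Formula (1) passes to this limit by dominated convergence.

By (7), we conclude that $|\delta E_{\varphi_j}(\hat u_j)[v]|\le 2s_j(x_j)\|v\|$ for all $v$, where $\varphi_j\to\varphi_\mu$ smoothly. So $\hat u_j$ is almost minimal for $\varphi_\mu$. By Theorem 2.1, $\mu$ is critical. ∎

We next show that the widths respond to a local increase of the metric. Fix a nonzero smooth function $\chi\ge0$ on $M$. Let $g_N$ be $g$, or the product of $g$ with a flat metric on the torus. The next proof is Almgren's filling argument [A1].

**Lemma 4.2.** *There is $c_0=c_0(M,g,\chi)>0$, independent of the family, such that for every $u\in\mathcal P$ the class $\lambda$ vanishes on the open set $\{x\in\Omega:\int\chi\,d\mu_x(u)<2c_0\}$.*

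*Proof.* Choose a smooth map $M\to S^n$ of mod $2$ degree one that is constant outside a closed ball on which $\chi>0$. Let $f:Z\to S^n$ be its composition with the $M$-component of $u$. On the set in question, $\operatorname{Area}(f|_{Z_x})\le Cc_0$.

Let $\mathsf c$ be an $m$-cycle in this set, finely subdivided and in general position. For each of its simplices $\sigma$, of any dimension, put $C_\sigma=f_\#q^{-1}(\sigma)$. We regard these as flat chains mod $2$ [Fl]. All of them have mass at most $Cc_0$. For vertices this is the area bound. For the other simplices it follows from fineness, since (N1) bounds the mass by $C(Z,u)(\operatorname{diam}\sigma)^{\dim\sigma}$.

In $S^n$, a cycle of dimension between $1$ and $n-1$ bounds a chain of at most $C(n)$ times its mass. To see this, take geodesic cones and average over the vertex. So for $\dim\sigma<m$ we can inductively choose chains $D_\sigma$ of mass at most $Cc_0$ with
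$$\partial D_\sigma=C_\sigma+\sum_{\sigma'\text{ facet of }\sigma}D_{\sigma'}.$$
For $\dim\sigma=m$, the right side is an $n$-cycle of mass at most $Cc_0$. If $c_0$ is small, it is zero by the constancy theorem. Summing over the $m$-simplices gives $f_\#q^{-1}(\mathsf c)=0$. Since $u$ is homotopic to $G$, we get $\langle\lambda,\mathsf c\rangle=0$. ∎

Let $W_k(t)$ be the width for the metric $(1+t\chi)g_N$, with $F$ unchanged. The following Lusternik–Schnirelmann argument appears in [LS], where the idea is credited to Song.

**Lemma 4.3.** *For $0\le s<t$ and $1\le k\le p$,*
$$W_k(t)\ge W_{k-1}(s)+c_0(t-s).$$

*Proof.* Let $(u,\Omega')$ be a $k$-competitor, with area measures $\mu_x$ for $g_N$. Cover $\Omega'$ by the open sets
$$\Omega_1=\Big\{x\in\Omega':\int\chi\,d\mu_x>c_0\Big\},\qquad\Omega_2=\Big\{x\in\Omega':\int\chi\,d\mu_x<2c_0\Big\}.$$
Since $\lambda|_{\Omega_2}=0$ and $\lambda^k|_{\Omega'}\neq0$, we have $\lambda^{k-1}|_{\Omega_1}\ne0$. On $\Omega_1$, inequality (5) gives
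$$F((1+t\chi)\mu_x)\ge F((1+s\chi)\mu_x)+c_0(t-s).$$
Take the supremum over $\Omega_1$, and then the infimum over competitors. ∎

## 5. Proof of Theorem B

**Lemma 5.1.** *For any smooth metric, the finite sums of areas of minimal maps form a Lebesgue null set.*

*Proof.* Fix a closed oriented surface $S$, possibly disconnected. Up to diffeomorphism, its conformal structures are represented by countably many smooth finite-dimensional families of metrics $h_\theta$. A weakly conformal harmonic map is a critical point of the energy $E(u,h_\theta)$ in both variables, and the critical value is its area.

Near a harmonic pair $(u_0,\theta_0)$, the tension field is a smooth Fredholm map from a $C^{2,\alpha}$ chart of pairs to $C^{0,\alpha}(u_0^*TM)$. Choose a finite-dimensional complement to the range of its differential. Near $(u_0,\theta_0)$, the preimage of this complement is a smooth finite-dimensional manifold containing all nearby harmonic pairs.

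Apply Sard's theorem to the restriction of $E$ to this manifold. Countably many such neighbourhoods suffice, since the smooth maps form a separable subset of $C^{2,\alpha}$. There are also only countably many $S$. ∎

Take $N=M$ and $\rho\equiv1$, and put $g_t=(1+t\chi)g$. Let $p$ be the least positive integer with $c_0\tau p>C_0p^{m/n}$. Then $p\le C\tau^{-n/2}$. Fix the corresponding nodal family and its genus bound $\gamma$.

If $W_k(\tau)=W_k(0)$ for all $k\le p$, then Lemma 4.3 gives $W_p(0)\ge c_0\tau p$. This contradicts Proposition 3.1. So $W_k(\tau)>W_k(0)$ for some $k$.

For a metric $g'$, let $\mathcal A(g')$ be the set of masses of critical measures that vanish on $U$. By Lemma 5.1 it is a null set. Since $\operatorname{supp}\chi\subset U$, the set $\mathcal A(g_t)$ does not depend on $t$.

The width $W_k$ is continuous in the metric, because $(1+\varepsilon)^{-1}g'\le g''\le(1+\varepsilon)g'$ implies the same inequalities for all areas. By the intermediate value theorem, there is $t\in(0,\tau)$ with
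$$W_k(t)\notin\mathcal A(g_t).$$
This condition is open in the metric. Indeed, suppose $g^j\to g_t$ and $a_j\in\mathcal A(g^j)$ converge to $a$. Corollary 2.5 gives a limiting critical measure of mass $a$, and it vanishes on the open set $U$. So $a\in\mathcal A(g_t)$.

Hence, for every metric near $g_t$, the critical measure given by Theorem 4.1 charges $U$. One of its minimal surfaces meets $U$, and has area at most $2W_k\le Cp^{m/n}\le C\tau^{-m/2}$.

Since $\tau$ is arbitrary, the metrics with a minimal surface meeting $U$ contain an open dense set. This holds both among all metrics and within each conformal class. Intersect these sets over a countable basis of open sets $U$. Finally, a finite union of closed minimal surfaces is a compact null set, so it is not dense. ∎

## 6. Proof of Theorem A

Suppose that $M$ has only finitely many closed minimal surfaces, possibly none, and that any two which meet have rational area ratio.

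As in [MN], we will contradict the sublinear growth of the widths. Counting sums of areas is not enough, because disconnected unions can have too many different total areas. Instead we choose $F$ so that all its widths are close to integers.

### 6.1 The functional

Let $K$ be the union of the minimal surfaces, with connected components $K_1,\dots,K_r$. By assumption there are $a_i>0$ such that $\frac12|\Sigma|\in a_i\mathbb N$ for every closed minimal surface $\Sigma\subset K_i$. Here $\mathbb N=\{1,2,\dots\}$. Write
$$\mathcal S=\mathbb N\cup\bigcup_i a_i\mathbb N=\{s_1<s_2<\cdots\}.$$
Then $s_j\ge cj$ for some $c>0$.

Put $b_0=1$, and let $b_j$ be the least number greater than $b_{j-1}$ with $s_jb_j\in\mathbb Z$. Then $b_j\le b_{j-1}+1/s_j$. Choose a smooth $\rho$ with $\rho'>0$, $\rho(0)=1$ and $\rho(s_j)=b_j$. It satisfies
$$s\rho(s)\in\mathbb Z\quad\text{for }s\in\mathcal S,\qquad\rho(s)\le C\log(2+s)\quad\text{for }s\geq 0. \tag{8}$$

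We now make the following choices, in order.

1. Choose an open set $O\supset K$ and a smooth $\zeta:M\to\mathbb R$ that is locally constant on $O$ and equals $i$ on $K_i$. Choose a nonzero smooth $\chi:M\to[0,1]$ with support disjoint from $K$.

2. By (8), choose $p$ so large that
$$\Lambda:=2C_0p^{m/n}\,\rho(2C_0p^{m/n})<p-1 .$$
Fix the family of Proposition 3.1. This fixes $D$ and $\gamma$.

3. Choose $t_*\in(0,1]$ such that, for $0\le t\le t_*$, every minimal map for $(1+t\chi)g$ of genus at most $\gamma$ and area at most $2\Lambda$ misses $\operatorname{supp}\chi$. This is possible by Corollary 2.5. Such a map is then minimal for $g$.

4. Let $Y=(\mathbb R/\ell\mathbb Z)^d$, where $d>D$ is even and $\ell>4(1+\Lambda/s_1)$. Put $N=M\times Y$ and
$$\kappa\big((z,y),(z',y')\big)=\kappa_0\big(\operatorname{dist}(y,y')^2\big).$$
The distance is that of the standard flat metric $dy^2$. The function $\kappa_0$ is smooth, with $\kappa_0(0)=1$, $\kappa_0'<0$ on $[0,1)$, and $\kappa_0=0$ on $[1,\infty)$.

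This fixes $F$. On $N$ we use the metrics
$$g_{t,R}=(1+t\chi)(g+R^2dy^2),\qquad 0\le t\le t_*,\quad R\ge1 .$$
Since $F(\mu)\le\mu(N)\rho(\mu(N))$, the competitor $(G,\Omega)$ shows that
$$W_k(g_{t,R})\le\Lambda\quad\text{for }0\le k\le p. \tag{9}$$

For $b\in\mathbb R^d$ define
$$\Theta_b(z,y)=(z,\,y+\zeta(z)b),\qquad H_\mu(b)=F\big((\Theta_b)_*\mu\big).$$
The map $\Theta_b$ moves the parts lying over different $K_i$ by different translations of $Y$. Call $\mu$ *unstable* if $D^2H_\mu(0)$ is negative definite. This is an open condition on $\mu$, and it does not involve the metric $g_{t,R}$.

### 6.2 Critical measures for large $R$

**Lemma 6.1.** *Fix $t\in[0,t_*]$ and $\varepsilon>0$. For all large $R$, every critical measure $\mu$ for $g_{t,R}$ with $F(\mu)\le\Lambda$ is supported in $O\times Y$. Moreover, either $\mu$ is unstable or $\operatorname{dist}(F(\mu),\mathbb Z)<\varepsilon$.*

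*Proof.* Let $\mu_j$ be such measures for $R_j\to\infty$. It suffices to prove the conclusions along a subsequence. Assume $\mu_j\to\mu$. The functions $\varphi_j=\varphi_{\mu_j}$ depend only on $y$, and converge smoothly to $\varphi_\mu$.

**Step 1: the limit.** The metrics $\varphi_jg_{t,R_j}$ have uniformly bounded geometry. By (F1), $2\mu_j$ is the sum of the area measures of a bounded number of minimal maps, and we may take this number constant.

Follow one such sequence of maps, $u_j=(f_j,y_j)$. By (F1), its area is bounded below and the oscillation of $y_j$ is $O(1/R_j)$. So $y_j$ lifts to $\mathbb R^d$, and we may assume that it converges uniformly to a constant $y_*$.

Put $e_j=e(f_j)+R_j^2e(y_j)$. The harmonic map equation for $y_j$ says that, for all smooth $\mathbb R^d$-valued $\eta$,
$$\int(1+t\chi(f_j))\Big[\varphi_j(y_j)R_j^2\langle dy_j,d\eta\rangle\operatorname{vol}+\big(\nabla\varphi_j(y_j)\cdot\eta\big)\,e_j\Big]=0 .$$
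Taking $\eta$ constant gives $\nabla\varphi_\mu(y_*)=0$ in the limit. Taking $\eta$ to be $y_j$ minus one of its values gives $R_j^2\int|dy_j|^2=O(1/R_j)$.

Since $u_j$ is conformal, it follows that $\int(e(f_j)-a(f_j))\to0$. In the equation obtained by varying $f_j$, the terms containing $dy_j$ are $o(1)\|v\|_\infty$, and the factor $\varphi_j(y_j)$ tends uniformly to a positive constant. So $f_j$ is almost minimal in $(M,g)$ for the weight $1+t\chi$.

By Theorem 2.1 and the choice of $t_*$, the measures $(f_j)_*e_j$ converge to a sum of area measures of $g$-minimal maps. This limit is supported in $K$, where $\chi=0$. By (F1) for $u_j$, the image of $f_j$ lies in $O$ for large $j$. This proves the first assertion.

Grouping the maps by their limit points $y_*$, we obtain
$$\mu=\sum_\alpha\nu_\alpha\otimes\delta_{y_\alpha},\qquad\nabla\varphi_\mu(y_\alpha)=0,$$
with distinct points $y_\alpha$. By (F2), each $\nu_\alpha$ is a nonempty sum of measures $\frac12\mathcal H^2|_\Sigma$, with repetitions allowed. Its mass $m_\alpha$ is at least $s_1$. So there are at most $\Lambda/s_1$ points $y_\alpha$.

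**Step 2: distinct points do not interact.** Join $y_\alpha$ to $y_\beta$ if their distance is less than $1$. By the choice of $\ell$, each component of this graph lifts isometrically to $\mathbb R^d$. Put $\rho'_\alpha=\rho'(\kappa\mu(y_\alpha))>0$. In such a component,
$$0=\nabla\varphi_\mu(y_\alpha)=2\sum_{\beta}m_\beta(\rho'_\alpha+\rho'_\beta)\,\kappa_0'(|y_\alpha-y_\beta|^2)\,(y_\alpha-y_\beta).$$
So every point with a neighbour is a convex combination of its neighbours. This is impossible at an extreme point of the convex hull of the component. Hence every component is a single point, and
$$F(\mu)=\sum_\alpha m_\alpha\rho(m_\alpha).$$

**Step 3: the alternative.** Suppose each $\nu_\alpha$ is supported in a single $K_i$. Then $m_\alpha\in\mathcal S$, so $F(\mu)\in\mathbb Z$ by (8). Hence $\operatorname{dist}(F(\mu_j),\mathbb Z)\to0$.

Otherwise $\zeta$ is nonconstant on the support of some $\nu_\alpha$. Since $\kappa_0$ vanishes to infinite order at $1$, distinct points $y_\alpha$ do not interact in the Taylor expansion of $H_\mu$. Thus
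$$H_\mu(b)=F(\mu)+\kappa_0'(0)|b|^2\sum_\alpha\rho'(m_\alpha)\iint(\zeta(z)-\zeta(z'))^2\,d\nu_\alpha(z)\,d\nu_\alpha(z')+O(|b|^3).$$
The coefficient of $|b|^2$ is negative. So $\mu$ is unstable, and so is $\mu_j$ for large $j$. ∎

### 6.3 Avoiding unstable measures

An unstable measure has $d$ descending directions, and $d$ exceeds the number $D$ of parameters. This lets a sweepout avoid it.

**Lemma 6.2.** *For $t,\varepsilon,R$ as in Lemma 6.1 and $0\le k\le p$, we have $\operatorname{dist}(W_k(g_{t,R}),\mathbb Z)<\varepsilon$.*

*Proof.* Suppose not. Let $W=W_k(g_{t,R})$, and let $\mathcal C$ be the set of critical measures with $F=W$. By (9) and Lemma 6.1, all of them are unstable and supported in $O\times Y$.

For $u\in\mathcal P$ and $x\in\overline\Omega$ put $H_{u,x}(b)=F(\mu_x(\Theta_b\circ u))$. This differs from $H_{\mu_x(u)}(b)$ only through the Jacobian of $\Theta_b$ along the tangent planes of the slice. That Jacobian is smooth in $b$, with bounds independent of $u$ and $x$. It equals $1$ on $O\times Y$, where $\Theta_b$ is a local isometry. So, whenever $\mu_x(u)$ has mass at most $\Lambda+1$,
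$$\|H_{u,x}-H_{\mu_x(u)}\|_{C^2(\{|b|\le1\})}\le C\,\mu_x(u)\big(N\setminus(O\times Y)\big).$$

Let $\mathbf d$ be the bounded Lipschitz distance on measures. The mass of a closed set is upper semicontinuous under weak convergence. So each $\mu\in\mathcal C$ has a number $r_\mu\in(0,1)$ such that
$$D^2H_{u,x}(b)\le-2r_\mu\,\mathrm{Id}\quad\text{whenever }|b|\le r_\mu\text{ and }\mathbf d(\mu_x(u),\mu)\le r_\mu .$$
Define $s(\nu)=\sup_{\mu\in\mathcal C}(r_\mu-\mathbf d(\nu,\mu))_+$. This function is continuous, at most $1$, and positive on $\mathcal C$. For $s=s(\mu_x(u))$ and any unit vector $\mathbf e$, Taylor's formula gives
$$H_{u,x}(s\mathbf e)\le H_{u,x}(0)+|\nabla H_{u,x}(0)\cdot\mathbf e|-s^3. \tag{10}$$

Take $k$-competitors $(u^j,\Omega_j)$ whose levels tend to $W$. By (3), the map $x\mapsto\nabla H_{u^j,x}(0)$ from $\overline\Omega\subset\mathbb R^D$ to $\mathbb R^d$ is continuous. Since $d>D$, it is within $1/j$ of a smooth nowhere vanishing map. Normalize that map and rotate it by the complex structure of $\mathbb R^d$. This gives a continuous unit vector field $\mathbf e_j(x)$ with $|\nabla H_{u^j,x}(0)\cdot\mathbf e_j(x)|\le1/j$.

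Let $b^j:\mathbb R^D\to\mathbb R^d$ be smooth and within $1/j$ of $s(\mu_x(u^j))\mathbf e_j(x)$ on $\overline\Omega$. Define $\tilde u^j\in\mathcal P$ by
$$\tilde u^j(a)=\Theta_{b^j(q(a))}(u^j(a)),\qquad a\in Z.$$
If the approximation $b^j$ is close enough, (10) gives
$$F(\mu_x(\tilde u^j))\le F(\mu_x(u^j))+2/j-s(\mu_x(u^j))^3\quad\text{for }x\in\overline\Omega. \tag{11}$$
So the levels of $(\tilde u^j,\Omega_j)$ also tend to $W$.

By Theorem 4.1, along a subsequence there are $x_j\in\overline{\Omega_j}$ with $\mu_{x_j}(\tilde u^j)\to\mu\in\mathcal C$. Inequality (11) forces $s(\mu_{x_j}(u^j))\to0$. Hence $b^j(x_j)\to0$, and therefore $\mu_{x_j}(u^j)\to\mu$ as well. By continuity $s(\mu)=0$, which contradicts $\mu\in\mathcal C$. ∎

### 6.4 Conclusion

Put $t_k=kt_*/p$ for $0\le k\le p$, and let $\varepsilon=\min\big(\frac14,\frac{c_0t_*}{2p}\big)$. Choose $R$ so large that Lemma 6.1 holds for each $t_k$.

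By Lemma 6.2, each $W_k(g_{t_k,R})$ is at distance less than $\varepsilon$ from an integer $n_k\ge0$. By Lemma 4.3,
$$W_k(g_{t_k,R})\ge W_{k-1}(g_{t_{k-1},R})+2\varepsilon .$$
So $n_k>n_{k-1}$, and $n_p\ge p$. Hence $W_p(g_{t_*,R})>p-1>\Lambda$, which contradicts (9). This proves Theorem A. ∎
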